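\documentclass[10pt,twoside,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\loc}{{\rm loc}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vfi}{\varphi}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Real}{Re}

\title[The Painlev\'e problem in Carnot groups]{The Painlev\'e problem for homogeneous linear PDE in Carnot groups}
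\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cL$ be a homogeneous left invariant operator on a Carnot group, of order less than the homogeneous dimension, with $\cL$ and $\cL^t$ hypoelliptic. If $\cL$ has real coefficients, we show that a compact set is nonremovable for bounded $\cL$-solutions exactly when it carries a nonzero positive measure with bounded potential. The same holds for complex coefficients if the transpose or the adjoint of $\cL$ is a multiple of $\cL$. For general complex coefficients the statement is false: we exhibit an operator and a nonremovable set which carries no nonzero measure with bounded potential, not even a complex one. For every $\cL$ and every finite $p$ we also describe the removable sets for $L^p_\loc$ solutions, by a condition which depends on $\cL$ only through its order.
\end{abstract}

\maketitle

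\section{Introduction}\label{sec:intro}

The usual way to show that a set is not removable for a linear equation is to place a positive measure on it and convolve with a fundamental solution. This paper asks whether all nonremovable sets can be detected in this way. We are mainly interested in bounded solutions, for which Hausdorff measure does not decide removability.

For the Cauchy--Riemann operator the answer is affirmative. This is Tolsa's theorem \cite{To} that analytic capacity $\gamma$ is comparable to its positive version $\gamma_+$, which solved Painlev\'e's problem. Its proof combines an induction on scales, originating in \cite{MTV}, with a $Tb$ theorem of Nazarov, Treil and Volberg \cite{NTV2}. Volberg \cite{Vo} obtained the analogue for Lipschitz harmonic functions, Prat \cite{Pr} for signed Riesz kernels, and Mazalov \cite{Ma} for second order elliptic operators with constant complex coefficients in $\R^n$, $n\ge3$. All these kernels are even or odd. This matters, because a $Tb$ theorem requires information about an operator and about its transpose. The Euclidean theory for $L^p$ solutions with $p<\infty$ is older and is governed by Bessel capacities; see \cite{HP} and \cite[Chapters 2 and 3]{AH}.

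Chousionis and Tyson \cite{CT} studied left invariant operators $\cL$, homogeneous of degree $\lambda<Q$, on a Carnot group of homogeneous dimension $Q$, with $\cL$ and $\cL^t$ hypoelliptic. They characterized the removable sets for BMO and H\"older solutions. For $L^p_\loc$ solutions they found the critical dimension $Q-\lambda p'$, but no characterization. In the bounded case they proved that $E$ is removable if $\cH^{Q-\lambda}(E)=0$ and is not removable if $\dim E>Q-\lambda$. Boone \cite{Bo} recently described the removable sets for Campanato, H\"older and $L^p_\loc$ solutions, $p<\infty$, and for Lipschitz harmonic functions, as the null sets of capacities of Harvey--Polking type. In the first two cases he compared these capacities with Hausdorff content. For Lipschitz harmonic functions see also \cite{CMT}.

Our main results are Theorems \ref{thm:bounded} and \ref{thm:example}. Write $k$ for the fundamental solution of $\cL$. Theorem \ref{thm:bounded} says that \emph{if one of $\overline{\cL}$, $\cL^t$, $\cL^*$ is a constant multiple of $\cL$, then $\gamma\approx\gamma_+$, and a compact set is nonremovable for bounded $\cL$-solutions if and only if it carries a positive measure $\mu\ne0$ with $\mu*k\in L^\infty$.} This covers every operator of \cite{CT} with real coefficients, although $k$ may change sign and need not be related to its transpose. It also covers all formally self-adjoint operators in that class, and all homogeneous elliptic operators of order less than $n$ with constant complex coefficients in $\R^n$.

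One would like to remove the hypothesis altogether. Theorem \ref{thm:example} shows that this is impossible: \emph{for an explicit operator on a group of step two, there is a compact set which is nonremovable for bounded solutions and carries no complex measure $\sigma\neq0$ with $\sigma*k\in L^\infty$.} The failure is peculiar to $p=\infty$. For $p<\infty$ and any $\cL$, Theorem \ref{thm:lp} characterizes removability by Riesz potentials of positive measures. That theorem is an adaptation of the Euclidean argument, and we include it to complete the scale.

For real operators our proof uses no $L^2$ theory of singular integrals. We truncate a dual potential on balls where it crosses a fixed level, somewhat as in the usual proof of the boxing inequality. In the other two cases we keep Tolsa's induction, but a pigeonhole argument reduces matters to almost positive distributions, for which a $T1$ theorem suffices.

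Section \ref{sec:background} fixes notation and Section \ref{sec:tools} collects three basic lemmas. Sections \ref{sec:lp} and \ref{sec:bounded} treat $L^p_\loc$ solutions and bounded solutions. Section \ref{sec:example} contains the counterexample and some questions.

\section{Definitions and notation}\label{sec:background}

\subsection{Carnot groups}

Let $\G$ be a Carnot group with identity $0$, dilations $\delta_r$, homogeneous dimension $Q$, Haar measure $dx$ and Carnot--Carath\'eodory metric $d$. Let $X_1,\dots,X_{m_1}$ be an orthonormal basis of left invariant horizontal vector fields. For a word $\alpha=(\alpha_1,\dots,\alpha_l)$ put $X_\alpha=X_{\alpha_1}\cdots X_{\alpha_l}$ and $|\alpha|=l$. A ball $B$ is open, with center $x_B$ and radius $r_B$, and $aB=B(x_B,ar_B)$. Functions and distributions are complex valued unless we say otherwise. Measures are finite and compactly supported, and $\|\nu\|$ denotes total variation.

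\subsection{Left invariant homogeneous operators}

Throughout the paper
$$
\cL=\sum_{|\alpha|=\lambda}c_\alpha X_\alpha,\qquad c_\alpha\in\C,\qquad 1\le\lambda<Q,\qquad s:=Q-\lambda,
$$
and both $\cL$ and its transpose $\cL^t$ are hypoelliptic. The pairing $\ang{\cdot,\cdot}$ is bilinear, $\overline\cL$ has the coefficients $\overline{c_\alpha}$, and $\cL^*=\overline{\cL^t}$. Constants implicit in $\lesssim$ and $\approx$ depend only on $\G$ and $\cL$. We set
$$
\|\psi\|_B=\max_{0\le|\alpha|\le\lambda}r_B^{|\alpha|}\sup_B|X_\alpha\psi|,\qquad
[\psi]_B=\max_{1\le|\alpha|\le\lambda}r_B^{|\alpha|}\sup_B|X_\alpha\psi|.
$$
Integration along horizontal curves gives $\|\psi-\psi(x_B)\|_B\lesssim[\psi]_B$.

By Folland \cite[Theorem 2.1 and Corollary 2.8]{Fo}, $\cL$ has a unique fundamental solution $k$ which is smooth off $0$ and homogeneous of degree $-s$, and $k(x^{-1})$ is the corresponding kernel for $\cL^t$. Put $K(x,y)=k(y^{-1}x)$ and
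$$
K\nu(x)=\nu*k(x)=\int K(x,y)\,d\nu(y),\qquad K^t\nu(x)=\int K(y,x)\,d\nu(y).
$$
These operators extend to compactly supported distributions $T$, and $\cL KT=K\cL T=T$. We have $\ang{KT,g}=\ang{T,K^tg}$ if $g$ is bounded, compactly supported, and smooth near $\supp T$. By homogeneity,
\begin{equation}\label{eq:kernel}
|X_\alpha K(x,y)|\lesssim d(x,y)^{-s-|\alpha|},\qquad|\alpha|\le\lambda,
\end{equation}
where $X_\alpha$ acts on either one of the variables.

\begin{definition}
A compact set $E$ is \emph{removable for $L^p_\loc$ $\cL$-solutions} if, for every open $U\supset E$, each $f\in L^p_\loc(U)$ with $\cL f=0$ in $U\setminus E$ satisfies $\cL f=0$ in $U$. When $p=\infty$ we speak of \emph{bounded $\cL$-solutions}. We define
\begin{align*}
\gamma(E)&=\sup\{|\ang{T,1}|:\ \supp T\subset E,\ \|KT\|_\infty\le1\},\\
\gamma_+(E)&=\sup\{\mu(E):\ \mu\ge0,\ \supp\mu\subset E,\ \|K\mu\|_\infty\le1\}.
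\end{align*}
\end{definition}

\section{Partitions of unity, localization and duality}\label{sec:tools}

The first lemma is the partition of unity of Harvey and Polking \cite{HP}. It was brought to Carnot groups in \cite{CT} by means of tiles; we need it for balls.

\begin{lemma}\label{lem:partition}
Let $\cB$ be a finite family of balls such that the balls $\frac18B$ are disjoint. There are nonnegative $\vfi_B\in C_c^\infty(B)$ with $\|\vfi_B\|_B\lesssim1$ and $\sum_B\vfi_B=1$ on $\bigcup_B\frac12B$.
\end{lemma}

\begin{proof}
Number the balls so that $r_1\ge r_2\ge\cdots$. Translating and dilating a fixed function, choose $\psi_j\in C_c^\infty(B_j)$ with $0\le\psi_j\le1$, $\psi_j=1$ on $\frac12B_j$ and $\|\psi_j\|_{B_j}\lesssim1$. Let $\vfi_j=\psi_j\prod_{i<j}(1-\psi_i)$, so that $\sum\vfi_j=1-\prod(1-\psi_j)$. By comparison of volumes, a point lies in boundedly many balls of $\cB$ with radius in a given interval $[r,2r)$. Hence $\sum_{i\le j}|X_\beta\psi_i|\lesssim r_j^{-|\beta|}$ for $1\le|\beta|\le\lambda$. Now apply the product rule.
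\end{proof}

Next comes a version of Vitushkin's localization.

\begin{lemma}\label{lem:local}
If $|f|\le1$ on a ball $B$ and $\vfi\in C_c^\infty(B)$, then
$$
|\ang{\cL f,\vfi}|\lesssim r_B^s\|\vfi\|_B\qquad\text{and}\qquad\|K(\vfi\,\cL f)\|_\infty\lesssim\|\vfi\|_B.
$$
\end{lemma}

\begin{proof}
The first bound follows from $\ang{\cL f,\vfi}=\int f\cL^t\vfi$. For the second, write
$$
\vfi\,\cL f=\cL(\vfi f)+\sum_{|\beta|<\lambda}X_\beta(a_\beta f),\qquad a_\beta\in C_c^\infty(B),\quad|a_\beta|\lesssim r_B^{|\beta|-\lambda}\|\vfi\|_B.
$$
Apply $K$, and use $K\cL(\vfi f)=\vfi f$, \eqref{eq:kernel}, and $\int_Bd(x,y)^{-s-|\beta|}dy\lesssim r_B^{\lambda-|\beta|}$.
\end{proof}

In particular $\gamma(\overline B)\lesssim r_B^s$. If $\supp T\subset E$ and $\|KT\|_\infty\le1$, the lemma with $f=KT$ gives
\begin{equation}\label{eq:localcap}
|\ang{T,\vfi}|\lesssim\gamma(E\cap\overline B)\,\|\vfi\|_B,\qquad\vfi\in C_c^\infty(B).
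\end{equation}
If moreover $\vfi=1$ near $x$, then $KT-K(\vfi T)$ is continuous near $x$, and so
\begin{equation}\label{eq:cotlar}
|\ang{T,(1-\vfi)K(x,\cdot)}|\lesssim1+\|\vfi\|_B.
\end{equation}
Finally, \emph{$E$ is removable for bounded $\cL$-solutions if and only if $\gamma(E)=0$.} Indeed, if $\gamma(E)>0$, a suitable $KT$ shows that $E$ is not removable. If $\gamma(E)=0$ and $f\in L^\infty_\loc(U)$ is a solution off $E$, then for $\vfi$ supported in a small ball the distribution $\vfi\,\cL f$ is supported in $E$ and has bounded potential. Hence $\ang{\cL f,\vfi}=0$.

The third lemma is a standard separation argument.

\begin{lemma}\label{lem:dual}
If $t>\gamma_+(E)$, there is $g\in C_c^\infty(\G)$ with $\|g\|_1\le t$ and $\Real K^tg>1$ on $E$.
\end{lemma}

\begin{proof}
Otherwise the convex set $\{\Real K^tg|_E:\|g\|_1\le t\}$ misses the open convex set $\{u\in C(E,\R):u>1\}$. The Hahn--Banach theorem gives a probability measure $\mu$ on $E$ with $\Real\ang{K\mu,g}\le1$ whenever $\|g\|_1\le t$. Then $\|K(t\mu)\|_\infty\le1$, so $\gamma_+(E)\ge t$.
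\end{proof}

\section{Removable sets for $L^p_\loc$ $\cL$-solutions}\label{sec:lp}

\begin{theorem}\label{thm:lp}
Let $1\le p<\infty$. A compact set $E$ is nonremovable for $L^p_\loc$ $\cL$-solutions if and only if it carries a positive measure $\mu\ne0$ with
\begin{equation}\label{eq:riesz}
\int d(\cdot,y)^{\lambda-Q}\,d\mu(y)\in L^p_\loc(\G).
\end{equation}
\end{theorem}

The proof follows the smooth truncation method of Maz'ya, Adams--Polking and Hedberg; see \cite[Chapter 3]{AH}.

\begin{proof}[Proof of Theorem \ref{thm:lp}]
If \eqref{eq:riesz} holds, then $K\mu\in L^p_\loc$ and $E$ is not removable. Suppose that $E\ne\emptyset$ carries no such measure. Then $p>1$, since for $p=1$ a point mass would do. Let $q=p'$, let $B\supset E$ be a ball, and let $I$ be convolution on the right with a positive kernel which is smooth off $0$ and homogeneous of degree $-s$.

For each $\ve>0$ there is a real $h\in C_c^\infty(B)$ with $\|h\|_q<\ve$ and $Ih>1$ on $E$. If not, the proof of Lemma \ref{lem:dual} would give a probability measure $\mu$ on $E$ with $I^t\mu\in L^p(B)$, and this measure would satisfy \eqref{eq:riesz}. Passing to a smooth majorant of $|h|$, we may assume $h\ge0$.

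Put $u=Ih$ and let $\cM$ be the Hardy--Littlewood maximal operator. For $1\le j=|\beta|<\lambda$, splitting the integral at distance $r$ gives $|X_\beta u|\lesssim r^{\lambda-j}\cM h+r^{-j}u$. Thus $|X_\beta u|\lesssim(\cM h)^{j/\lambda}$ wherever $u\le1$. For $|\beta|=\lambda$ we have $\|X_\beta u\|_q\le C_q\|h\|_q$, because convolution with a distribution which is smooth off $0$ and homogeneous of degree $-Q$ is bounded on $L^q$ \cite[\S1]{Fo}.

Fix a smooth $\Theta:\R\to[0,1]$ equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Then $\psi=\Theta(u)$ equals $1$ near $E$, $0\le\psi\le2u$, and by the chain rule
$$
|X_\alpha\psi|\lesssim(\cM h)^{|\alpha|/\lambda}+\sum_{|\beta|=\lambda}|X_\beta u|,\qquad1\le|\alpha|\le\lambda.
$$
So $X_\alpha\psi\to0$ in $L^q_\loc$ as $\ve\to0$, for $0\le|\alpha|\le\lambda$. If $f\in L^p_\loc(U)$ is a solution off $E$ and $\vfi\in C_c^\infty(U)$, then $\ang{\cL f,\vfi}=\int f\cL^t(\vfi\psi)\to0$. Hence $E$ is removable.
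\end{proof}

\section{Removable sets for bounded $\cL$-solutions}\label{sec:bounded}

\begin{theorem}\label{thm:bounded}
Suppose that at least one of $\overline\cL$, $\cL^t$, $\cL^*$ is a constant multiple of $\cL$. Then there is $C=C(\G,\cL)$ such that
$$
\gamma_+(E)\le\gamma(E)\le C\gamma_+(E)
$$
for every compact $E\subset\G$. In particular, $E$ is nonremovable for bounded $\cL$-solutions if and only if it carries a positive measure $\mu\ne0$ with $K\mu\in L^\infty$.
\end{theorem}

For instance, if $k$ is positive, the condition is that $\int d(\cdot,y)^{\lambda-Q}d\mu(y)$ be bounded. Only the inequality $\gamma\le C\gamma_+$ needs proof.

\subsection{Operators with real coefficients}

If $\overline\cL$ is a multiple of $\cL$, then after multiplication by a unimodular constant $\cL$ and $k$ are real. The real and imaginary parts of $T$ then have potentials bounded by $\|KT\|_\infty$. So this case of Theorem \ref{thm:bounded} follows from the next proposition, which is valid for every $\cL$.

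\begin{proposition}\label{prop:real}
If $T$ is a real distribution with $\supp T\subset E$ and $\|KT\|_\infty\le1$, then $|\ang{T,1}|\lesssim\gamma_+(E)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:dual} it suffices to prove $|\ang{T,1}|\lesssim\|g\|_1$ for $g\in C_c^\infty(\G)$ with $\Real K^tg>1$ on $E$. Put $\theta(x,\rho)=\rho^{-s}\int_{B(x,\rho)}|g|$.

Fix $x\in E$. The function
$$
\rho\mapsto\Real\int_{d(x,y)>\rho}K(y,x)g(y)\,dy
$$
is continuous, exceeds $1$ at $\rho=0$, and vanishes for large $\rho$. It therefore equals $1$ at some $r_0>0$. Let $r=r_x\ge r_0$ be a point at which $\rho^{-1/2}\theta(x,\rho)$ attains its maximum over $[r_0,\infty)$. Thus
\begin{equation}\label{eq:doubling}
\theta(x,\rho)\le(\rho/r)^{1/2}\,\theta(x,r)\qquad\text{for all }\rho\ge r_0.
\end{equation}
Let $B=B(x,r)$, $g_B=g\chi_{16B}$ and $v_B=\Real K^t(g-g_B)-1$. We claim that
\begin{equation}\label{eq:goodball}
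\|g_B\|_1+r^s\|v_B\|_{8B}\lesssim\int_B|g|.
\end{equation}
The bound for $g_B$ is \eqref{eq:doubling} with $\rho=16r$. By \eqref{eq:kernel}, \eqref{eq:doubling} and the choice of $r_0$,
$$
[v_B]_{8B}\lesssim\sum_{l\ge0}2^{-l}\theta(x,2^lr)\lesssim\theta(x,r),\qquad
|v_B(x)|\lesssim\sum_{l\ge0,\ 2^lr_0\le32r}\theta(x,2^lr_0)\lesssim\theta(x,r).
$$
This proves \eqref{eq:goodball}.

By compactness and the Vitali covering lemma, there is a finite disjoint family of these balls $B$ such that the balls $3B$ cover $E$. Apply Lemma \ref{lem:partition} to the balls $8B$, and call the resulting functions $\vfi_B$. Near $E$ we have
$$
1=\Real K^tg-\sum_B\vfi_B\,(\Real K^tg_B+v_B).
$$
Since $T$ is real, it follows that
$$
\ang{T,1}=\Real\ang{KT,g}-\sum_B\Real\ang{K(\vfi_BT),g_B}-\sum_B\ang{T,\vfi_Bv_B}.
$$
Lemma \ref{lem:local} and \eqref{eq:goodball} now give $|\ang{T,1}|\lesssim\|g\|_1+\sum_B\int_B|g|\le2\|g\|_1$.
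\end{proof}

\subsection{Symmetric and self-adjoint operators}

For the rest of this section we assume that $\cL^t$ or $\cL^*$ is a multiple of $\cL$. Then $K(y,x)$ equals $cK(x,y)$ or $c\overline{K(x,y)}$ for a constant $c$ with $|c|=1$. For a measure $\nu$ define
$$
N\nu(x,r)=\sup_{\rho\ge r}\left(\Big|\int_{d(x,y)>\rho}K(x,y)\,d\nu(y)\Big|+\frac{|\nu|(\overline B(x,\rho))}{\rho^s}\right),
$$
and define $N^t\nu$ in the same way with $K(y,x)$. Our assumption is used only through the identity $N^t\mu=N\mu$ for positive $\mu$. Both quantities are subadditive in $\nu$ and decrease to $0$ as $r\to\infty$. Summing \eqref{eq:kernel} over dyadic annuli gives
\begin{equation}\label{eq:N}
\begin{aligned}
N\nu(x',r)&\lesssim N\nu(x,r)&&\text{if }d(x,x')\le r,\\
N\nu(x,\kappa r)&\lesssim\kappa^{-s}N\nu(x,r)&&\text{if }0<\kappa\le1,
\end{aligned}
\end{equation}
and likewise for $N^t$. By a \emph{scale function} we mean a positive $1$-Lipschitz function on $\G$.

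\begin{lemma}\label{lem:stop}
Let $F\neq\emptyset$ be compact, $\nu$ a measure, $t>0$, and $\tau$ a scale function. There is a scale function $\Phi\ge\tau$ such that $N\nu(x,\Phi(x))\lesssim t$ for all $x\in\G$, and $N\nu(x,\Phi(x))\gtrsim t$ for all $x\in F$ with $\Phi(x)>\tau(x)$. The same holds for $N^t$.
\end{lemma}

\begin{proof}
Let $r(y)=\inf\{r>0:N\nu(y,r)\le t\}$ and
$$
\Phi(x)=\inf_{y\in F}\big(\max\{\tau(y),r(y)\}+d(x,y)\big).
$$
Given $x$, there is $y\in F$ with $r(y)+d(x,y)<2\Phi(x)$. Then $N\nu(y,2\Phi(x))\le t$, and \eqref{eq:N} gives the upper bound. If $x\in F$ and $\Phi(x)>\tau(x)$, then $\Phi(x)\le r(x)$. So $N\nu(x,\Phi(x)/2)>t$, and \eqref{eq:N} gives the lower bound.
\end{proof}

We shall quote two facts. Let $(Y,d_*)$ be a geometrically doubling metric space, and let $\sigma$ be a positive measure on $Y$ with $\sigma(B(z,r))\le C_0r^s$ for all balls. Call $H$ a \emph{standard kernel} if $|H(z,w)|\le C_0d_*(z,w)^{-s}$ and
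$$
|H(z,w)-H(z',w)|+|H(w,z)-H(w,z')|\le C_0\frac{d_*(z,z')}{d_*(z,w)^{s+1}}
$$
whenever $d_*(z,z')\le\frac12d_*(z,w)$. Suppose also that $H$ is bounded on $\supp\sigma\times\supp\sigma$, so that it defines a bounded operator on $L^2(\sigma)$.

\begin{itemize}
\item[(A)] If $H$ is antisymmetric and $|\int H(z,w)\,d\sigma(w)|\le C_0$ on $\supp\sigma$, then the norm of this operator is bounded in terms of $C_0$, $s$ and the doubling constant. This is a special case of the main theorem of \cite{HM}, the weak boundedness property being trivial.
\item[(B)] If the norm of the operator is at most $C_0$, then for all measures $\nu$ on $Y$ and $t>0$,
$$
\sigma\Big\{z:\sup_{\rho>0}\Big|\int_{d_*(z,w)>\rho}H(z,w)\,d\nu(w)\Big|>t\Big\}\le C(C_0,s)\frac{\|\nu\|}t.
$$
This is the weak type estimate for the maximal operator in \cite{NTV1}.
\end{itemize}

The next lemma uses the idea of suppressing a kernel, due to Nazarov, Treil and Volberg \cite{NTV2}.

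\begin{lemma}\label{lem:weak}
Let $\mu\ge0$, and let $\Phi$ be a scale function with $N\mu(x,\Phi(x))\le M$ for all $x$. Then for every measure $\nu$ and every $t>0$,
$$
\mu\{x:N\nu(x,\Phi(x))+N^t\nu(x,\Phi(x))\ge t\}\lesssim M\|\nu\|/t.
$$
\end{lemma}

\begin{proof}
We may assume $M=1$. Since $\mu(\overline B(x,\rho))\le\rho^s$ for $\rho\ge\Phi(x)$, the Vitali covering lemma takes care of the terms $\rho^{-s}|\nu|(\overline B(x,\rho))$.

For the other terms, let $Y=\{(x,a)\in\G\times\R^Q:|a|\le\Phi(x)\}$, with the metric $d_*=\max\{d(x,y),|a-b|\}$. Let $\sigma$ be the measure which projects to $\mu$ and is uniformly distributed on each fiber. A ball of radius $r$ about $(x,a)$ has measure $\lesssim r^s$. This is clear for $r\ge\Phi(x)/2$, and for smaller $r$ the measure is $\lesssim\Phi(x)^s(r/\Phi(x))^Q$.

Fix a Lipschitz function $\chi:[0,\infty)\to[0,1]$ equal to $0$ on $[0,\frac16]$ and to $1$ on $[\frac13,\infty)$, and put
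$$
H((x,a),(y,b))=K(x,y)\,\chi\Big(\frac{d(x,y)}{\Phi(x)+\Phi(y)}\Big).
$$
Where $H\ne0$ we have $d\le d_*\le6d$, so $H$ is a standard kernel by \eqref{eq:kernel}. Moreover $|H|\lesssim\Phi(x)^{-s}$, and $H=K(x,y)$ when $d(x,y)\ge\Phi(x)$. Together with $N\mu=N^t\mu$, these facts give
\begin{equation}\label{eq:cancel}
\Big|\int_{d_*(z,w)>\rho}H(z,w)\,d\sigma(w)\Big|+\Big|\int_{d_*(z,w)>\rho}H(w,z)\,d\sigma(w)\Big|\lesssim1,\qquad\rho\ge0.
\end{equation}
Here changing the truncation from $d_*$ to $d$ affects only the annulus $\rho<d_*\le6\rho$. By (A), the antisymmetric part of $H$ has norm $\lesssim1$ on $L^2(\sigma)$.

For the symmetric part we use an argument of Krein; compare \cite{Br}. Let $S$ be its real or imaginary part, and consider the self-adjoint operator
$$
Af(z)=\int S(z,w)(f(w)-f(z))\,d\sigma(w).
$$
Suppose that $f$ has $\frac12$-H\"older seminorm at most $1$ on $\supp\sigma$, and let $d_*(z,z')=r$. The region $d_*(z,w)\le2r$ contributes $O(r^{1/2})$ to each of $Af(z)$ and $Af(z')$. Elsewhere the difference of the integrands is
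$$
(S(z,w)-S(z',w))(f(w)-f(z'))+S(z,w)(f(z')-f(z)),
$$
whose integral is $O(r^{1/2})$ by the kernel bounds and \eqref{eq:cancel}. Thus $A$ multiplies the seminorm by at most a constant $C_1\lesssim1$. Since $A^nf$ has mean zero for $n\ge1$, we get $\|A^nf\|_2=O(C_1^n)$. So the spectral measure of $f$ is supported in $[-C_1,C_1]$. H\"older functions are dense in $L^2(\sigma)$, whence $\|A\|\le C_1$. By \eqref{eq:cancel}, $S$ also has norm $\lesssim1$.

Now apply (B) to $H$ and to its transpose, with $\nu$ placed on $\G\times\{0\}$. For $z=(x,a)$ and $\rho\ge\Phi(x)$, the truncated integrals in (B) are exactly those in $N\nu$ and $N^t\nu$.
\end{proof}

We can now deal with distributions which are close to a positive measure at a given scale.

\begin{lemma}\label{lem:almost}
Let $T$ be compactly supported with $\|KT\|_\infty\le1$, let $\tau$ be a scale function, and let $F$ be a finite set. Suppose that $\mu\ge0$, $\omega\ge0$ and $\nu$ are measures on $F$ with
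\begin{equation}\label{eq:approx}
\Big|\ang{T,\psi}-\int\psi\,d(\mu+\nu)\Big|\le\int[\psi]_{B(y,\tau(y)/2)}\,d\omega(y),\qquad\psi\in C^\infty(\G).
\end{equation}
If $h$ is a measure with $N^th(x,\tau(x))\ge t>0$ on $F$, then $\|\mu\|\lesssim\|\nu\|+\|\omega\|+\|h\|/t$.
\end{lemma}

\begin{proof}
Put $J(x,r)=\int\tau(y)(r+d(x,y))^{-s-1}d\omega(y)$. We first show that
\begin{equation}\label{eq:Nmu}
N\mu(x,r)\lesssim1+N\nu(x,r)+J(x,r)\qquad\text{for }r\ge\tau(x).
\end{equation}
For $\rho\ge r$ choose $\vfi\in C_c^\infty(B(x,2\rho))$ with $0\le\vfi\le1$, $\vfi=1$ on $B(x,\rho)$ and $\|\vfi\|_{B(x,2\rho)}\lesssim1$. Let $\psi$ be either $\rho^{-s}\vfi$ or $(1-\vfi)K(x,\cdot)$. Then $|\ang{T,\psi}|\lesssim1$ by Lemma \ref{lem:local} and \eqref{eq:cotlar}, and $|\int\psi\,d\nu|\lesssim N\nu(x,r)$. Since $\tau(y)\le\rho+d(x,y)$, we also have
$$
[\psi]_{B(y,\tau(y)/2)}\lesssim\tau(y)(\rho+d(x,y))^{-s-1}.
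$$
By \eqref{eq:approx}, $|\int\psi\,d\mu|$ is controlled by the right side of \eqref{eq:Nmu}. The first choice of $\psi$ bounds the densities of $\mu$, and hence the difference between smooth and sharp truncations. The second choice then gives \eqref{eq:Nmu}.

Apply Lemma \ref{lem:stop} to $F$, $\mu$, $\tau$ and a level $M$, obtaining $\Phi$. Fix $M=M(\G,\cL)$ so large that, by \eqref{eq:Nmu}, $N\nu(x,\Phi(x))+J(x,\Phi(x))\ge2$ whenever $x\in F$ and $\Phi(x)>\tau(x)$. Every $x\in F$ then satisfies at least one of
$$
N\nu(x,\Phi(x))\ge1,\qquad N^th(x,\Phi(x))\ge t,\qquad J(x,\Phi(x))\ge1.
$$
By Lemma \ref{lem:weak}, the first two conditions define sets of $\mu$-measure $\lesssim\|\nu\|$ and $\lesssim\|h\|/t$. For the third, note that $\Phi(x)+d(x,y)\ge\max\{\Phi(y),d(x,y)\}$, and that $\mu(B(y,\rho))\lesssim\rho^s$ for $\rho\ge\Phi(y)$. Therefore
$$
\int J(x,\Phi(x))\,d\mu(x)\lesssim\int\frac{\tau(y)}{\Phi(y)}\,d\omega(y)\le\|\omega\|.\qedhere
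$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounded} in the remaining cases]
Fix $R>0$. For $\Lambda>0$ let $\beta(\Lambda)$ be the supremum of $\gamma(E)/\|g\|_1$ over all nonempty compact sets $E$ and measurable functions $g$ such that
\begin{equation}\label{eq:pair}
g=0\text{ off }B(0,R),\qquad|g|\le\Lambda,\qquad\Real K^tg\ge1\text{ on }E,
\end{equation}
with $\sup\emptyset=0$. By Lemma \ref{lem:dual} it suffices to bound $\beta(\Lambda)$ independently of $R$ and $\Lambda$.

For such a pair, $1\lesssim\Lambda r^\lambda+r^{-s}\|g\|_1$ for all $r>0$, so $\|g\|_1\gtrsim\Lambda^{-s/\lambda}$. Also $E\subset B(0,R+C\|g\|_1^{1/s})$, so $\gamma(E)\lesssim R^s+\|g\|_1$. Hence $\beta(\Lambda)\lesssim1+R^s\Lambda^{s/\lambda}$. We shall prove that for $0<\kappa<1/100$,
\begin{equation}\label{eq:recursion}
\beta(\Lambda)\le C_\kappa+C\sqrt\kappa\,\beta(2\Lambda),
\end{equation}
where $C=C(\G,\cL)$ and $C_\kappa=C(\G,\cL,\kappa)$. Choosing $\kappa$ with $C\sqrt\kappa\le2^{-1-s/\lambda}$ and iterating, we obtain $\beta(\Lambda)\le2C_\kappa$, as required.

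Fix $E$ and $g$ as in \eqref{eq:pair}, and $T$ supported in $E$ with $\|KT\|_\infty\le1$. The implicit constants below do not depend on $\kappa$.

\smallskip
\emph{Step 1: a sequence of coverings.} Let $n_0=\lceil1/\kappa\rceil$ and $t_n=A^{n-n_0-1}$ for $0\le n\le n_0$, where $A\ge2$ is a large constant depending on $\kappa$. There is $r_*>0$ with $N^tg(x,r_*)\ge\frac12$ on $E$. So Lemma \ref{lem:stop}, with $\tau\equiv r_*$, gives scale functions $\tau_n$ such that
$$
N^tg(x,\tau_n(x))\approx t_n\qquad\text{for all }x\in E.
$$
If $A$ is large, then $\tau_{n+1}\le\kappa\tau_n$ on $E$, since otherwise \eqref{eq:N} would give $t_{n+1}\lesssim\kappa^{-s}t_n$.

Let $\cB_n$ be a maximal family of balls $B=B(x,\kappa\tau_n(x))$, $x\in E$, such that the balls $\frac18B$ are disjoint. It is finite. Since $\tau_n$ is $1$-Lipschitz, the balls $\frac12B$ cover $E$ and the balls $2B$ have bounded overlap. Let $\{\vfi_B\}_{B\in\cB_n}$ be given by Lemma \ref{lem:partition}, and put $g_B=g\chi_{2B}$.

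Let $B\in\cB_n$ and $x\in E\cap\frac32B$. The function $g-g_B$ vanishes on $B(x,r_B/2)$ and equals $g$ outside $B(x,\tau_n(x))$. Hence $N^t(g-g_B)(x,r)\lesssim\kappa^{-s}t_n$ for all $r>0$. For large $A$ it follows that, for these $x$,
\begin{equation}\label{eq:gB}
\Real K^tg_B(x)\ge\tfrac12,\qquad\text{and}\qquad N^tg_B(x,\tau_{n+1}(x))\gtrsim t_{n+1}\quad\text{if }n<n_0.
\end{equation}
Set
$$
a_B=\gamma(E\cap\overline B),\qquad W=\max_n\sum_{B\in\cB_n}a_B,\qquad V_n=\sum_{B\in\cB_n}|\ang{T,\vfi_B}|.
$$
By \eqref{eq:gB}, the pair $(E\cap\overline B,2g_B)$ satisfies \eqref{eq:pair} with $2\Lambda$ in place of $\Lambda$. Thus
\begin{equation}\label{eq:W}
W\lesssim\beta(2\Lambda)\|g\|_1.
\end{equation}

\smallskip
\emph{Step 2: a generation with little cancellation.} By \eqref{eq:localcap}, $|\ang{T,1}|\le V_n\lesssim W$ for all $n$. So we can fix $n<n_0$ with $V_{n+1}-V_n\lesssim\kappa W$.

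In what follows, $B\in\cB_n$ and $D\in\cB_{n+1}$ range over intersecting pairs. For these, $r_D\le2\kappa r_B$ and $x_D\in\frac32B$, so each $D$ occurs with boundedly many $B$. Choose $|\zeta_B|=1$ so that $T_B=\zeta_B\vfi_BT$ satisfies $\ang{T_B,1}\ge0$, and let $z_{BD}=\ang{T_B,\vfi_D}$. Then $\sum_{B,D}z_{BD}=V_n$. Since $[\vfi_B]_D\lesssim\kappa$, \eqref{eq:localcap} gives
$$
|z_{BD}|\le\vfi_B(x_D)|\ang{T,\vfi_D}|+C\kappa a_D.
$$
Summing, we find $\sum|z_{BD}|\le V_{n+1}+C\kappa W\le V_n+C'\kappa W$. The identity $\big|z-|z|\big|^2=2|z|(|z|-\Real z)$ and the Cauchy--Schwarz inequality now yield
\begin{equation}\label{eq:phase}
\sum_{B,D}\big|z_{BD}-|z_{BD}|\big|\lesssim\sqrt\kappa\,W.
\end{equation}

\smallskip
\emph{Step 3: conclusion.} Fix $B$. Let $\mu$, $\nu$ and $\omega$ have masses $|z_{BD}|$, $z_{BD}-|z_{BD}|$ and $C\kappa a_D$, respectively, at the points $x_D$. For smooth $\psi$, \eqref{eq:localcap} gives
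$$
|\ang{T_B,\vfi_D(\psi-\psi(x_D))}|\lesssim a_D[\psi]_D\le2\kappa a_D[\psi]_{B(x_D,\tau_{n+1}(x_D)/2)}.
$$
So \eqref{eq:approx} holds for $T_B$ with $\tau=\tau_{n+1}$. Also $\|KT_B\|_\infty\lesssim1$ by Lemma \ref{lem:local}. After dividing by a constant we may apply Lemma \ref{lem:almost} with $h=g_B$, in view of \eqref{eq:gB}. Summing the result over $B$ and using \eqref{eq:phase}, we get
$$
|\ang{T,1}|\le\sum_{B,D}|z_{BD}|\lesssim\sqrt\kappa\,W+\kappa W+\|g\|_1/t_0.
$$
Together with \eqref{eq:W}, this proves \eqref{eq:recursion}.
\end{proof}

\begin{corollary}
If $\cL^t$ or $\cL^*$ is a multiple of $\cL$, and the sets $E_j$ and $E=\bigcup_{j\ge1}E_j$ are compact, then $\gamma(E)\lesssim\sum_j\gamma(E_j)$.
\end{corollary}

\begin{proof}
Let $\mu\ge0$ be supported in $E$ with $\|K\mu\|_\infty\le1$. Then $N\mu\lesssim1$ by Lemma \ref{lem:local} and \eqref{eq:cotlar}. If $g\in C_c^\infty(\G)$ and $\Real K^tg>1$ on $E_j$, Lemma \ref{lem:weak} with a small constant $\Phi$ gives $\mu(E_j)\lesssim\|g\|_1$. Hence $\mu(E_j)\lesssim\gamma_+(E_j)$ by Lemma \ref{lem:dual}. Sum over $j$ and apply Theorem \ref{thm:bounded}.
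\end{proof}

\section{A nonremovable set which no measure detects}\label{sec:example}

Let $\mathbb H$ be the first Heisenberg group, with coordinates $(x',t)\in\R^2\times\R$ and horizontal fields $X,Y$ satisfying $[X,Y]=\partial_t$. Let $\G=\mathbb H\times V_1\times V_2\times V_3$, where each $V_j$ is a copy of $\R^6$ with variable $y_j$ and Laplacian $\Delta_j$. Put
$$
P=-X^2-Y^2+\partial_t-\sum_{j=1}^3a_j\Delta_j,\qquad(a_1,a_2,a_3)=(1,e^{i\pi/3},e^{-i\pi/3}).
$$
We take $\cL=P^9$, so that $Q=22$, $\lambda=18$ and $s=4$.

\begin{theorem}\label{thm:example}
Both $\cL=P^9$ and $\cL^t$ are hypoelliptic. There is a compact set $E\subset\G$ which is not removable for bounded $\cL$-solutions, and on which the only complex measure $\sigma$ with $K\sigma\in L^\infty$ is $\sigma=0$. In particular $\gamma_+(E)=0<\gamma(E)$.
\end{theorem}

The construction exploits two features of $k$. Its values on the spaces $V_j$ point in three directions which positively span $\C$, and its values at $x$ and $x^{-1}$ can differ.

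\subsection{The fundamental solution}

By the theorem of Helffer and Nourrigat \cite{HN}, a homogeneous left invariant operator is hypoelliptic if it is injective on the smooth vectors of every nontrivial irreducible unitary representation $\pi$. For such a vector $v\ne0$ we have $\Real(\pi(P)v,v)\ge\frac12\sum_i\|\pi(X_i)v\|^2>0$, and the same holds for $P^t$. So $P$, $P^t$ and their powers are hypoelliptic.

The heat kernel $p_u$ of $X^2+Y^2$ is a Schwartz function, and $p_u(0,t)=u^{-2}F(t/u)$, where $F(t)=c_1\cosh^{-2}(c_2t)$ with $c_1,c_2>0$ \cite{Ga,Hu}. Put
$$
h_u(x',t,y)=p_u(x',t-u)\,(4\pi u)^{-9}\exp\Big(-\sum_j\frac{|y_j|^2}{4a_ju}\Big).
$$
Then $h_u=u^{-11}h_1\circ\delta_{1/\sqrt u}$, $\int h_u=1$ and $\partial_uh_u=-Ph_u$. Integration by parts in $u$ shows that $\frac1{8!}\int_0^\infty u^8h_u\,du$ is a homogeneous fundamental solution of $P^9$, so it equals $k$. On the center $Z=\{x'=0\}$ of $\G$ we obtain
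$$
k(0,t,y)=c\int_0^\infty u^{-3}F\Big(\frac tu-1\Big)\exp\Big(-\sum_j\frac{|y_j|^2}{4a_ju}\Big)\,du,\qquad c>0.
$$
Hence there is $c_0>0$ with $k(0,0,y)=c_0a_j^2|y|^{-4}$ for $y\in V_j\setminus\{0\}$. Since $F$ is even and strictly decreasing on $[0,\infty)$, we also have $k(0,1,y)>k(0,-1,y)>0$ for $y\in V_1$.

Let $\rho^j$ be normalized surface measure on the unit sphere of $V_j$. As $|y|^{-4}$ is the Newtonian kernel of $\R^6$,
\begin{equation}\label{eq:spheres}
K\rho^j=K^t\rho^j=c_0a_j^2\qquad\text{on }\supp\rho^j.
\end{equation}
Note that the numbers $a_j^2$ are the three cube roots of unity.

Let $\rho_+=\rho^1$, let $\rho_-$ be its translate to height $t=1$, and let $S_\pm=\supp\rho_\pm$. By rotational symmetry there are constants $z>z'>0$ with
$$
K\rho_+|_{S_-}=K^t\rho_-|_{S_+}=z,\qquad K\rho_-|_{S_+}=K^t\rho_+|_{S_-}=z'.
$$
For $0<\ve\le1$ put
$$
v_\pm=1\pm i\ve,\qquad\Pi_\ve=\tfrac12(v_+\rho_++v_-\rho_-),\qquad w_\ve=\tfrac12(zv_+^2-z'v_-^2).
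$$
On $S_+$ we have $2K\Pi_\ve=c_0v_++z'v_-$ and $2K^t\overline{\Pi_\ve}=c_0v_-+zv_+$. On $S_-$ we have $2K\Pi_\ve=c_0v_-+zv_+$ and $2K^t\overline{\Pi_\ve}=c_0v_++z'v_-$. Therefore
\begin{equation}\label{eq:identity}
K^t\overline{\Pi_\ve}-\frac{\overline{v_\pm}}{v_\pm}\,K\Pi_\ve=\pm\frac{w_\ve}{v_\pm}\qquad\text{on }S_\pm.
\end{equation}
The essential point is that $w_\ve\to(z-z')/2\ne0$ as $\ve\to0$.

\subsection{Replacing a sphere by small copies}

A \emph{sphere measure} is the image of some $\rho^j$ under a map $x\mapsto x_0\delta_r(x)$ with $x_0\in Z$. It gives mass $O(r^5)$ to balls of radius $r$. Since $5>s$, both of its potentials are continuous and vanish at infinity. A \emph{cloud} is a finite linear combination, with nonzero coefficients, of sphere measures with disjoint supports.

Fix a sphere measure $\rho$ with support $S$, a cloud $\Pi$ with $\Pi(\G)=1$, and $\theta>0$. For small $\ell>0$, let $\{x_i\}$ be a maximal $\ell$-separated subset of $S$. For $x\in\G$ let $i(x)$ be the first index of a point $x_i$ nearest to $x$. The masses $m_i=\rho\{x:i(x)=i\}$ are comparable to $\ell^5$, with constants depending on $\rho$. Define
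$$
r_i=(m_i/\theta)^{1/4},\qquad f_i(x)=x_i\delta_{r_i}(x),\qquad\rho[\Pi]=\sum_im_i\,(f_i)_\#\Pi.
$$
Since $r_i=O(\ell^{5/4})$, the measure $\rho[\Pi]$ is a cloud when $\ell$ is small. It has total mass $1$, and its support lies within $o(\ell)$ of $S$.

\begin{lemma}\label{lem:replace}
As $\ell\to0$, uniformly for $x\in\G$,
$$
K\rho[\Pi](x)=K\rho(x)+\theta\,K\Pi(f_{i(x)}^{-1}x)+o(1).
$$
The middle term tends to $0$ uniformly outside each neighborhood of $S$. The same statements hold for $K^t$.
\end{lemma}

\begin{proof}
By homogeneity, the $i$th summand of $\rho[\Pi]$ has potential $\theta\,K\Pi\circ f_i^{-1}$. If $i\ne i(x)$, then $d(x,x_i)\ge\ell/2$, so this potential is $O(m_i\,d(x,x_i)^{-4})$ at $x$. Fix $\eta>0$ and let $\ell\ll\eta$. Summing over dyadic annuli, we see that the indices $i\ne i(x)$ with $d(x,x_i)\le\eta$ contribute $O(\eta)$. The part of $\rho$ within $2\eta$ of $x$ contributes $O(\eta)$ to $K\rho(x)$. For the indices with $d(x,x_i)>\eta$, \eqref{eq:kernel} shows that replacing the $i$th summand by the restriction of $\rho$ to the $i$th cell changes the potential by $O(m_i\ell\eta^{-5})$; each such summand, in particular, has potential $O(m_i\eta^{-4})$. Let $\ell\to0$ and then $\eta\to0$.
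\end{proof}

We apply this to pairs of clouds on the same spheres,
$$
\nu=\sum_Sn_S\rho_S,\qquad g=\sum_Sq_Sn_S\rho_S.
$$
A \emph{move} is specified by one of the spheres $S$, a cloud $\Pi\in\{\rho^1,\rho^2,\rho^3,\Pi_\ve\}$, and a positive multiple $\xi=\theta n_S$ of $n_S$. It replaces $\rho_S$ by $\rho_S[\Pi]$ in $\nu$, and by $\rho_S[\overline\Pi]$ in $g$. It preserves $\nu(\G)$.

We call $x_i$ the parent of the new point $f_i(x)$, $x\in\supp\Pi$. By Lemma \ref{lem:replace} and continuity, the new values of $K\nu$ and $K^tg$ at $f_i(x)$ exceed their old values at the parent by
\begin{equation}\label{eq:increments}
\xi\,K\Pi(x)\qquad\text{and}\qquad q_S\,\xi\,K^t\overline\Pi(x),
\end{equation}
up to errors $o(1)$. On the other spheres both potentials change by $o(1)$. Considering separately a small neighborhood of $S$ and its complement, we also obtain
\begin{equation}\label{eq:sup}
\|K\nu_{\rm new}\|_\infty\le\max\Big\{\|K\nu\|_\infty,\ \sup_S|K\nu|+|\xi|\,\|K\Pi\|_\infty\Big\}+o(1).
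\end{equation}
Moves will be made one at a time. We choose $\ell$ so small each time that the errors in the entire construction add up to less than $1$, and we omit them when computing increments.

Given $S$ and $\zeta\in\C$, we can write $\zeta=\sum_{j=1}^3\xi_jc_0a_j^2$, where the $\xi_j$ are positive multiples of $n_S$ with $|\xi_j|\lesssim1+|\zeta|$. Make the move $(\rho^1,\xi_1)$ on $S$, then $(\rho^2,\xi_2)$ on each resulting sphere, and then $(\rho^3,\xi_3)$ on each sphere resulting from these. We call this a \emph{correction by $\zeta$}. It preserves $q_S$ and the argument of $n_S$. By \eqref{eq:spheres} and \eqref{eq:increments}, it adds $\zeta$ to $K\nu$ and $q_S\zeta$ to $K^tg$ on the descendants of $S$.

\subsection{The construction}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $\nu_0=\rho^1$, and let $E_0$ be a compact neighborhood of its support. We construct clouds $\nu_m$, $g_m$ and compact neighborhoods $E_m\subset E_{m-1}$ of $\supp\nu_m$ such that
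\begin{equation}\label{eq:goal}
\nu_m(\G)=1,\qquad\|K\nu_m\|_\infty\lesssim1,\qquad\|g_m\|\le\frac1m,\qquad\sup_{E_m}|K^tg_m-1|\le\frac1m.
\end{equation}

Suppose that $\nu_{m-1}$ and $E_{m-1}$ are given, and fix a small $\ve$. Start from the pair $\nu=\nu_{m-1}$, $g=|\nu_{m-1}|$. Each sphere $S$ will carry labels $\eta$ and $b$, with $|\eta|=1\le|b|$, such that
\begin{equation}\label{eq:labels}
n_S\text{ is a positive multiple of }\eta b,\qquad q_S=\overline\eta\,\overline b/b.
\end{equation}
Initially $\eta=n_S/|n_S|$ and $b=1$.

A \emph{cycle} consists of the following operations on every sphere $S$. First make the move with $\Pi=\Pi_\ve$ and $\xi=\eta/\overline b$. Give the copies of $S_\pm$ the labels $\eta$ and $bv_\pm$; this preserves \eqref{eq:labels}. Then correct each of these copies by the constant $-\xi\,K\Pi_\ve|_{S_\pm}$, keeping its labels.

The total increment of $K\nu$ in a cycle is zero. Since $q_S\xi=1/b$, it follows from \eqref{eq:increments} and \eqref{eq:identity} that the total increment of $K^tg$ is
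$$
q_S\,\xi\Big(K^t\overline{\Pi_\ve}-\frac{\overline{v_\pm}}{v_\pm}K\Pi_\ve\Big)\Big|_{S_\pm}
=\pm\frac{w_\ve}{bv_\pm}=\frac{w_\ve}{i\ve}\Big(\frac1b-\frac1{bv_\pm}\Big).
$$
These increments telescope. After $n$ cycles, every label satisfies $|b|=(1+\ve^2)^{n/2}$, we have $\|g\|=(1+\ve^2)^{n/2}\|\nu_{m-1}\|$, and on each sphere
$$
\Big|K^tg-\frac{w_\ve}{i\ve}\Big(1-\frac1b\Big)\Big|\le\big\|K^t|\nu_{m-1}|\big\|_\infty+1.
$$
Choose $n$ with $4m\le(1+\ve^2)^{n/2}\le8m$. Let $\nu_m$ be the resulting cloud $\nu$, and let $g_m=(i\ve/w_\ve)g$. Then
$$
\|g_m\|\le\frac{8m\ve}{|w_\ve|}\|\nu_{m-1}\|,\qquad
\sup_{\supp\nu_m}|K^tg_m-1|\le\frac1{4m}+\frac{\ve}{|w_\ve|}\Big(\big\|K^t|\nu_{m-1}|\big\|_\infty+1\Big).
$$
Since $w_\ve$ has a nonzero limit, both right sides are less than $1/m$ if $\ve$ was chosen small enough in terms of $m$ and $\nu_{m-1}$. Taking $\ell$ small in each of the finitely many moves keeps all spheres in the interior of $E_{m-1}$. By continuity of $K^tg_m$ we can then choose $E_m$.

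It remains to bound $K\nu_m$. All moves have $|\xi|\,\|K\Pi\|_\infty\lesssim1$, uniformly in $m$ and $\ve$. At any moment, the ancestry of a point of $\supp\nu$ consists of complete cycles followed by at most four moves. Hence $|K\nu|\lesssim1$ on $\supp\nu$ throughout the construction. Induction using \eqref{eq:sup} gives $\|K\nu\|_\infty\lesssim1$ throughout, and \eqref{eq:goal} is proved.

Let $E=\bigcap_mE_m$. A subsequence of $K\nu_m$ converges weak$^*$ to some $f\in L^\infty(\G)$. Along it, $\nu_m\to\cL f$ as distributions. Thus $\cL f$ is supported in $E$ and $\ang{\cL f,1}=1$, so $E$ is not removable.

Finally, let $\sigma$ be a complex measure on $E$ with $K\sigma\in L^\infty$, and let $\vfi\in C_c^\infty(\G)$. Then $K(\vfi\sigma)\in L^\infty$ by Lemma \ref{lem:local}. Convolve $g_m$ on the left with a smooth approximate identity. As $K^tg_m$ is continuous, we obtain in the limit
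$$
\Big|\int\vfi\,K^tg_m\,d\sigma\Big|\le\|K(\vfi\sigma)\|_\infty\|g_m\|.
$$
By \eqref{eq:goal}, $|\int\vfi\,d\sigma|\le\frac1m\big(\|K(\vfi\sigma)\|_\infty+\|\vfi\sigma\|\big)$ for every $m$. Hence $\sigma=0$.
\end{proof}

We end with two remarks.

\begin{remark}
By Proposition \ref{prop:real} and Lemma \ref{lem:local}, the set in Theorem \ref{thm:example} also supports no nonzero real distribution with bounded potential. No such example exists when $\G=\R^n$, since there $\cL^t=\pm\cL$.
\end{remark}

\begin{remark}
Theorem \ref{thm:example} shows that the hypothesis of Theorem \ref{thm:bounded} cannot be omitted. We do not claim that it is necessary for each individual operator, and we have not classified the complex operators for which $\gamma\approx\gamma_+$. The order $18$ was chosen to make $k$ explicit. We do not know whether there is a counterexample of order two, or one on the first Heisenberg group.
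\end{remark}

\end{document}
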